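# Hölder continuity and partial regularity for the fractional mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that flat flows of the fractional mean curvature flow, starting from a set of finite $s$-perimeter with negligible boundary, exist and are Hölder continuous in time with the sharp exponent $s/(1+s)$. This answers a question of De Luca, Diana and Ponsiglione. We then develop a local regularity theory for weak solutions. It consists of a space-time density estimate and a Brakke-type theorem whose only hypothesis is $L^1$-closeness to a half-space. For generic smooth initial sets in $\mathbb R^n$, and for strictly mean convex ones, we deduce that at almost every time the flow is classical outside a closed set of dimension at most $n-1-s$.

## 1. Introduction

Fix $n\ge2$ and $0<s<1$. Put $\sigma=1+s$, $K(z)=|z|^{-n-s}$, and
$$L(A,B)=\int_A\int_BK(x-y)\,dy\,dx,\qquad P(E)=L(E,E^c),$$
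$$H_E(x)=\mathrm{p.v.}\int(1-2\chi_E(y))K(x-y)\,dy .$$
The fractional mean curvature flow moves $\partial E$ with outer normal velocity $-H_E$.

Let $\operatorname{spt}E$ be the support of $\chi_E\,dx$. Set $\partial E=\operatorname{spt}E\cap\operatorname{spt}E^c$ and $d_E=\operatorname{dist}(\cdot,\operatorname{spt}E)-\operatorname{dist}(\cdot,\operatorname{spt}E^c)$. Following [ATW, LS], a *discrete flow* with step $h>0$ is a sequence $(E_k)$ in which $E_{k+1}$ is any minimizer of
$$E\mapsto P(E)+\frac1h\int_{E\Delta E_k}|d_{E_k}| .$$
Minimizers exist by the direct method, and $P(E_{k+1})\le P(E_k)$. A *flat flow* is a family $E(t)$ such that, along some sequence $h\to0$, $E_{\lfloor t/h\rfloor}\to E(t)$ in $L^1_{\rm loc}$ for every $t\ge0$.

### Previous results

Level set solutions were constructed in [Im, CS], and the level set version of the scheme converges to them [CMP]. Classical solutions exist for a short time [JL], but singularities form even in the plane [CSV].

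De Luca, Diana and Ponsiglione [DDP] proved $\frac12$-Hölder continuity of flat flows of periodic Lipschitz subgraphs, for a general class of perimeters. They state that Hölder continuity of the fractional flow from a set of finite fractional perimeter is unknown, and that density estimates are unknown even for regular bounded initial sets. The classical argument [LS] bounds the volume of a layer of width $\rho$ around $\partial E_k$ by $C\rho$. With $C\rho^s$ in its place, the resulting estimate diverges as $h\to0$. (For the volume-preserving scheme, an existence statement modelled on the classical argument appears in [DKK, Appendix A]. We do not use it.)

The regularity results for weak solutions that I know of are global statements about graphs. Cesaroni and Novaga [CN] treat entire Lipschitz graphs. Cameron [Cam] showed that a set at bounded distance from an entire Lipschitz subgraph eventually becomes a Lipschitz subgraph. Local results are available for the time-independent problem: see [CRS] for minimizers, [MSW, St] for stationary sets, and [KT] for density estimates for viscosity solutions. I know of no earlier local ε-regularity theorem or partial regularity theorem for the flow.

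### Results

A *test function* is a function $\varphi(x,t)$ with $\varphi,\nabla\varphi,D^2\varphi,\varphi_t$ continuous and $\nabla\varphi\neq0$.

**Definition.** Let $I$ be an interval. A relatively closed set $F\subset\mathbb R^n\times I$, with time slices $F_t$, is a *subflow* if the following hold at every $(x_0,t_0)\in F$ with $t_0>\inf I$.

* **(S1)** The point $(x_0,t_0)$ is a limit of points of $F\cap\{t<t_0\}$.
* **(S2)** If a test function $\varphi$, restricted to $F\cap\{t\le t_0\}$, has a local maximum at $(x_0,t_0)$, then $\varphi_t\ge|\nabla\varphi|\,H_{F_{t_0}}(x_0)$ there.

A *weak flow* is a pair $(F,G)$ of subflows with $F_t\cup G_t=\mathbb R^n$ and $|F_t\cap G_t|=0$ for every $t$. Its *interface* is $\Gamma=F\cap G$.

This is a set-theoretic viscosity formulation, with $F$ and $G$ the two phases. The curvature in (S2) is well defined by Section 2. Since $F$ and $G$ are closed, $t\mapsto\chi_{F_t}$ is continuous in $L^1_{\rm loc}$ for a weak flow.

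Write $Q_r(x,t)=B_r(x)\times(t-r^\sigma,t]$, $Q_r=Q_r(0,0)$ and $x=(x',x_n)$. Balls in $\mathbb R^{n-1}$ are denoted $B'_r$. Unless indicated otherwise, constants $c,C$ are *universal*: they depend only on $n$, $s$ and the exponent $\alpha$ below.

**Theorem 1 (Hölder continuity).** Let $P(E_0)<\infty$ and $|\partial E_0|=0$. Every sequence of discrete flows from $E_0$ with $h\to0$ has a subsequence converging to a flat flow. Every flat flow satisfies
$$|E(t)\Delta E(t')|\le C\,P(E_0)\,|t-t'|^{\frac{s}{1+s}}\qquad(t,t'\ge0).\tag{1.1}$$
There is a weak flow on $(0,\infty)$ with $|F_t\Delta E(t)|=0$ for every $t>0$, and
$$|\{\operatorname{dist}(\cdot,\Gamma_t)<r\}|\le C\,P(E_0)\,r^s\qquad(0<r^\sigma\le t).\tag{1.2}$$
There is a bounded admissible $E_0$ from which no flat flow is Hölder continuous with a larger exponent.

The assumption $|\partial E_0|=0$ is used only to attain the initial datum.

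**Theorem 2 (density estimate).** If $F$ is a subflow, $(x,t)\in F$ and $Q_r(x,t)\subset\mathbb R^n\times I$, then $|F\cap Q_r(x,t)|\ge c\,r^{n+\sigma}$.

**Theorem 3 (ε-regularity).** For every $\alpha\in(s,1)$ there is $\varepsilon_*>0$ with the following property. Let $(F,G)$ be a weak flow on $(-1,0]$ with
$$|(F\,\Delta\,\{x_n<0\})\cap Q_1|\le\varepsilon_* .$$
Then in $Q_{1/2}$ we have $F=\{x_n\le u(x',t)\}$ and $G=\{x_n\ge u(x',t)\}$, where
$$|\nabla u(x',t)-\nabla u(y',t')|\le C\big(|x'-y'|+|t-t'|^{1/\sigma}\big)^\alpha .$$
Moreover $u_t$ is continuous, and $u_t=-\sqrt{1+|\nabla u|^2}\,H_{F_t}$ pointwise.

No energy bound or multiplicity assumption is needed, and no flatness is assumed outside $B_1$. Theorems 2 and 3 both fail for the classical mean curvature flow, because thin slabs are stationary for it.

A point of $\Gamma$ is *regular* if, after a rotation, the flow is such a classical graph in a space-time neighbourhood of it. By Theorem 3 this does not depend on $\alpha$. Let $\operatorname{Sing}_t$ be the closed set of the remaining points of $\Gamma_t$. A flat flow has *finite variation* if, along some sequence defining it, $\sum_{1\le k\le T/h}|E_k\Delta E_{k-1}|$ stays bounded for each $T$.

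**Theorem 4 (partial regularity).**

(a) For every weak flow on an open interval, the regular points are dense in $\Gamma_t$ for a.e. $t$. They form a relatively open dense subset of $\Gamma$.

(b) For every flat flow as in Theorem 1 that has finite variation,
$$\dim_{\mathcal H}\operatorname{Sing}_t\le n-1-s\qquad\text{for a.e. }t>0 .$$

(c) Every flat flow from a bounded $C^2$ set with $H>0$ has finite variation. If $u_0\in C_c^\infty(\mathbb R^n)$, then for a.e. $\lambda>0$ the flat flow from $\{u_0>\lambda\}$ is unique and has finite variation.

Thus the conclusion of (b) holds after an arbitrarily small smooth perturbation of any bounded smooth initial set. I do not prove that every flat flow has finite variation, nor that the bound in (b) is optimal.

The main new idea is the following. At a fixed point $x$, the quantity $\operatorname{dist}(x,\Gamma_t)^\sigma$ can decrease only at a bounded rate. It must *increase* at a definite rate unless both phases fill a definite fraction of some ball around $x$. So the interface can reach $x$ only if $x$ has been "mixed" for a definite fraction of the preceding time. The fractional perimeter controls the measure of the mixed points.

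## 2. Curvature at a point with an exterior ball

Let $B$ be an open ball of radius $\rho$ with $y\in\partial B$ and $|B\cap E|=0$. Let $\kappa>0$ be the curvature of the unit ball. Comparing $E$ with $B^c$ gives
$$H_E(y)=-\kappa\rho^{-s}+2\int_{(E\cup B)^c}K(y-z)\,dz\in(-\infty,+\infty].$$
This has three consequences.

* **(H1)** $H_E(y)\ge-\kappa\rho^{-s}$. The same bound holds for the integrals truncated to $|z-y|>\delta$.
* **(H2)** There is $\theta_0>0$ such that $|E\cap B_\rho(y)|\le\theta_0\rho^n$ implies $H_E(y)\ge\rho^{-s}$. This follows by scaling from $\int_{B_\rho(y)\setminus B}K(y-z)\,dz=\infty$.
* **(H3)** Suppose $E^j$ has an exterior ball $B^j$ at $y^j$, with $y^j\to y$, $B^j\to B$ and $\limsup\chi_{E^j}\le\chi_E$ a.e. Then $H_E(y)\le\liminf H_{E^j}(y^j)$, by Fatou's lemma.

We also use the fractional isoperimetric inequality [FS]: balls minimize $P$ among sets of given finite volume.

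## 3. The discrete flow and Theorem 1

Write $d_k=d_{E_k}$ and $\ell=h^{1/\sigma}$. If $\partial E_k=\emptyset$, then $d_k\equiv\pm\infty$ and the sequence is constant from then on. Complements of a discrete flow form a discrete flow, so each statement below has a symmetric version.

### 3.1. One step

The first lemma is of a standard type; compare [CRS, CMP]. The proof of (b) uses the calibration idea of [Cab].

**Lemma 3.1.** There is $C_1\ge1$ such that the following hold.

(a) If $d_k(x)>C_1\ell$, then $d_{k+1}(x)\ge d_k(x)/2$. In particular, $E_k\Delta E_{k+1}\subset\{|d_k|\le C_1\ell\}$ up to a null set.

(b) If $E_{k+1}$ has an exterior ball at $y\in\operatorname{spt}E_{k+1}$, then $H_{E_{k+1}}(y)\le-d_k(y)/h$.

(c) If $y\in\partial E_{k+1}$, then $|E_{k+1}\cap B_\ell(y)|\ge c\ell^n$.

*Proof.* Put $E=E_{k+1}$. For a ball $B$ and $A=E\cap B$, comparison with $E\setminus A$ gives
$$L(A,E^c)-L(A,E\setminus A)\le-\frac1h\int_Ad_k.\tag{3.1}$$

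(a) Take $B=B_\rho(x)$ with $\rho=d_k(x)/2$. By the isoperimetric inequality, the left side of (3.1) is at least
$$L(A,B\setminus A)-L(A,B^c)=P(B\setminus A)-P(B)\ge-P(B)\frac{|A|}{|B|}.$$
Hence $\rho|A|/h\le C\rho^{-s}|A|$. This forces $|A|=0$ if $C_1$ is large.

(b) Shrink the exterior ball $B_\rho(z)$ so that its closure meets $\operatorname{spt}E$ only at $y$. Take $B=B_{\rho+\varepsilon}(z)$. Then $|A|>0$, and $\operatorname{spt}A$ shrinks to $y$ as $\varepsilon\to0$. For $x\in A$ put $E^x=E\setminus B_{|x-z|}(z)$.

The function $1-2\chi_{E^x}(\tilde x)$ is antisymmetric for a.e. $(x,\tilde x)\in A\times A$. So, with a truncated kernel, $\int_AH_{E^x}(x)\,dx$ equals the left side of (3.1). Removing the truncation by (H1) and Fatou's lemma, we get
$$\int_A\big(H_{E^x}(x)+d_k(x)/h\big)\,dx\le0 .$$
Choose a point where the integrand is nonpositive, let $\varepsilon\to0$, and use (H3).

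(c) By (a), $|d_k|\le C\ell$ on $B_\ell(y)$. Take $B=B_r(y)$, and put $m(r)=|A|>0$ and $q=1-s/n$. By (3.1),
$$c\,m^q\le P(A)\le2L(A,B^c)+C\ell^{-s}m .$$
For $r\le c\ell$ the last term can be absorbed, so $m(r)^q\le C\int_0^rm'(\rho)(r-\rho)^{-s}d\rho$. Integrating gives $g(r):=\int_0^rm^q\le Cr^{1-s}m(r)$. Hence $g'\ge c\,g^qr^{-(1-s)q}$, so $g\ge cr^{n+1-s}$ and $m\ge cr^n$. ∎

### 3.2. Mixed points

For a small universal $\theta>0$ define
$$M_r(E)=\big\{x:\ \min(|B_\rho(x)\cap E|,|B_\rho(x)\setminus E|)\ge\theta\rho^n\text{ for some }0<\rho\le r\big\}.$$
Each such ball $B$ satisfies $L(B\cap E,B\setminus E)\ge c\rho^{n-s}\ge cr^{-s}|B|$. Vitali's covering lemma therefore gives
$$|M_r(E)|\le Cr^sP(E).\tag{3.2}$$
Fix $\theta$ so that $2^n\theta\le\min(\theta_0,|B_1|)$ and, using Lemma 3.1(c),
$$\{|d_k|\le2C_1\ell\}\subset M_{3C_1\ell}(E_k)\qquad(k\ge1).\tag{3.3}$$

**Lemma 3.2.** Fix $x$, and put $w_k=|d_k(x)|^\sigma$.

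(a) The positive and negative parts of $d_k$ satisfy $d_{k+1}^\pm(x)^\sigma\ge d_k^\pm(x)^\sigma-C_2h$. In particular, $w_{k+1}\ge w_k-C_2h$.

(b) If $r\ge\max(3C_1\ell,2|d_{k+1}(x)|)$ and $x\notin M_r(E_{k+1})$, then $w_{k+1}\ge w_k+h$.

*Proof.* Suppose $a=d_{k+1}(x)\in(0,\infty)$, and let $y\in\operatorname{spt}E_{k+1}$ be nearest to $x$. Since $d_k$ is 1-Lipschitz, Lemma 3.1(b) gives
$$d_k(x)\le a-hH_{E_{k+1}}(y).\tag{3.4}$$

(a) By symmetry it suffices to treat the positive part. The claim is trivial if $d_k(x)\le C_1\ell$ or $a=\infty$. Otherwise $a\ge d_k(x)/2$. By convexity, (3.4) and (H1),
$$a^\sigma-d_k(x)^\sigma\ge\sigma d_k(x)^s\,(a-d_k(x))\ge-2\sigma\kappa h .$$

(b) By (3.3) and symmetry we may assume $a>2C_1\ell$. The ball $B_a(x)$ lies in the complement of $E_{k+1}$, and $x$ is not mixed. Hence
$$|E_{k+1}\cap B_a(y)|\le|E_{k+1}\cap B_{2a}(x)|\le\theta_0a^n .$$
By (H2) and (3.4), $d_k(x)\le a(1-ha^{-\sigma})$. Also $d_k(x)\ge-C_1\ell\ge-a/2$ by Lemma 3.1(a), and $ha^{-\sigma}\le\frac12$. Thus $|d_k(x)|\le a(1-ha^{-\sigma})$, which gives $w_k\le a^\sigma-h$. ∎

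Fix an integer $N\ge C_1^\sigma+1$.

**Proposition 3.3 (the swept region).** Let $k\ge0$ and $m\ge1$ be integers, and put $r=(mh)^{1/\sigma}$. The set
$$S_{k,m}=\{x:\ |d_j(x)|\le C_1r\text{ for some }j\in[k+Nm,\,k+2Nm]\}$$
satisfies $|S_{k,m}|\le Cr^sP(E_0)$.

*Proof.* Let $x\in S_{k,m}$, with corresponding index $j$. By Lemma 3.2(a), $|d_i(x)|\le Cr$ for $k\le i\le j$. So Lemma 3.2(b) is available at these steps with radius $C_3r$, where $C_3$ is universal.

Let $b(x)$ be the number of $i\in(k,k+2Nm]$ with $x\in M_{C_3r}(E_i)$. Summing the inequalities of Lemma 3.2,
$$C_1^\sigma mh\ge w_j-w_k\ge Nmh-(1+C_2)\,h\,b(x).$$
Hence $b\ge m/(1+C_2)$ on $S_{k,m}$. On the other hand, $\int b\le2Nm\cdot Cr^sP(E_0)$ by (3.2). ∎

### 3.3. Proof of Theorem 1

**Hölder continuity.** Let $k,p\ge1$. By Lemma 3.1(a), $E_k\Delta E_{k+p}$ is covered by the sets $\{|d_j|\le C_1\ell\}$ with $k\le j<k+p$. The first $N$ of these are estimated by (3.2) and (3.3). The others lie in the sets $S_{k,2^i}$ with $1\le 2^i\le p$. Summing a geometric series,
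$$|E_k\Delta E_{k+p}|\le CP(E_0)(ph)^{s/\sigma}.$$
Also $E_1\to E_0$ in $L^1_{\rm loc}$ as $h\to0$, by Lemma 3.1(a) and $|\partial E_0|=0$. Sets of bounded fractional perimeter are precompact in $L^1_{\rm loc}$. The Arzelà–Ascoli argument now gives existence and (1.1).

**The two phases.** Given a flat flow, pass to a subsequence along which
$$F^h=\bigcup_k\operatorname{spt}E_k\times\{kh\},\qquad G^h=\bigcup_k\operatorname{spt}E_k^c\times\{kh\}$$
converge in the Kuratowski sense. Let $F,G$ be the limits, restricted to $t>0$. Then $F_t\cup G_t=\mathbb R^n$. Up to null sets, $E(t)\subset F_t$ and $E(t)^c\subset G_t$.

Lemma 3.2(a) gives (S1). It also shows that each $(x,t)\in F$ is a limit of points of $F^h$ with times at most $t$.

Suppose $2Nr^\sigma\le t$. Put $m=\lfloor r^\sigma/h\rfloor$ and $k=\lfloor t/h\rfloor-\lfloor3Nm/2\rfloor$. The time window of $S_{k,m}$ contains a fixed neighbourhood of $t$.

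If $\operatorname{dist}(x,\Gamma_t)<r/2$, then for small $h$ the window contains indices $j,j'$ with $d_j(x)<r/2$ and $d_{j'}(x)>-r/2$. By Lemma 3.1(a), $d_i(x)$ cannot change sign while $|d_i(x)|>C_1\ell$. Hence $x\in S_{k,m}$ for all small $h$.

Fatou's lemma gives (1.2) for radii at most $ct^{1/\sigma}$, and a covering argument extends it to radii at most $t^{1/\sigma}$. In particular $|\Gamma_t|=0$, so $|F_t\Delta E(t)|=0$.

**Condition (S2).** Let $\varphi$ be as in (S2). Subtracting $|x-x_0|^4+(t-t_0)^2$, we may assume that the maximum is strict on $F\cap Z$, where $Z=\overline B_\delta(x_0)\times[t_0-\delta,t_0]$. Maximum points $(y_h,kh)$ of $\varphi$ on $F^h\cap Z$ then converge to $(x_0,t_0)$.

The set $E_k$ has an exterior ball of fixed radius at $y_h$. Inside $B_\delta(x_0)$ we have $\operatorname{spt}E_{k-1}\subset\{\varphi(\cdot,kh-h)\le\varphi(y_h,kh)\}$. Therefore
$$d_{k-1}(y_h)\ge-h\,\frac{\varphi_t}{|\nabla\varphi|}(x_0,t_0)+o(h).$$
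Lemma 3.1(b) and (H3) give (S2). The same argument applies to $G$.

**Sharpness.** For large $j$ put $r_j=2^{-j}$, $R_j=j^3r_j$ and $N_j=\lfloor j^{-2}r_j^{s-n}\rfloor$. Pack $N_j$ disjoint balls $B_{2R_j}(x_{j,i})$ into a cube of side $Cj^32^{-js/n}$. These sides are summable, so we can place the cubes in a row, accumulating at a single point. The set $E_0=\bigcup_{j,i}B_{r_j}(x_{j,i})$ is bounded, with $|\partial E_0|=0$ and $P(E_0)\le C\sum j^{-2}$.

Let $t=R_j^\sigma$. By (1.2), at most $CR_j^{s-n}\le N_j/2$ of the balls $B_{R_j}(x_{j,i})$ meet $\Gamma_t$, if $j$ is large. Each of the others lies in a single phase, and so contributes at least $|B_{r_j}|$ to $|E(t)\Delta E_0|$. Thus, along these times,
$$|E(t)\Delta E_0|\ge cj^{-2}r_j^s\ge c\,t^{s/\sigma}|\log t|^{-5}.\qquad∎$$

## 4. A maximum principle and Theorem 2

**Lemma 4.1.** Let $F$ be a subflow on $I\supset[t_1,t_2]$. Let $D\subset\mathbb R^n$ be compact and $\psi$ continuous on $D\times[t_1,t_2]$. Put
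$$f(t)=\max_{F_t\cap D}\psi(\cdot,t),\qquad\max\emptyset=-\infty .$$
Let $\lambda<\mu$, and let $g$ be bounded and measurable. Suppose that whenever $f(t)>\lambda$ there is a maximum point $x$ in the interior of $D$. If also $f(t)<\mu$, suppose that $\psi$ is a test function near $(x,t)$ and
$$\psi_t-|\nabla\psi|H_{F_t}(x)\le g(t).$$
Then $\hat f=\min(\max(f,\lambda),\mu)$ satisfies
$$\hat f(t_2)-\hat f(t_1)\le\int_{t_1}^{t_2}g\,\chi_{\{\lambda<f<\mu\}}\,dt .$$

*Proof.* Applying (S2) to $\psi-pt$ gives the following.

$(*)$ If $\lambda<f(t_0)<\mu$ and $f(t)\le f(t_0)+p(t-t_0)$ for $t<t_0$ near $t_0$, then $p\le g(t_0)$.

The function $\hat f$ is upper semicontinuous. By (S1), $\hat f(t_0)\le\limsup_{t\uparrow t_0}\hat f(t)$.

Let $p>\sup|g|$. We claim that $\hat f-pt$ is nonincreasing. Otherwise there are $t'<t''$ and an affine function $l$ of slope $p$ with $l(t')>\hat f(t')$ and $l(t'')<\hat f(t'')$. At the first time $t_0>t'$ with $\hat f\ge l$, we have $f(t_0)=l(t_0)\in(\lambda,\mu)$. This contradicts $(*)$.

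So $\hat f$ is differentiable a.e., and $\hat f(t_2)-\hat f(t_1)\le\int\hat f'$. At a point of differentiability, $\hat f'=0$ if $\hat f\in\{\lambda,\mu\}$, and $\hat f'\le g$ otherwise, by $(*)$. ∎

Fix $x$ and take $\psi(y)=-|y-x|^\sigma$, $D=\overline B_R(x)$, $\lambda=-R^\sigma$ and $\mu=0$. If $a(t)=\operatorname{dist}(x,F_t)\in(0,R)$ and $y$ is a nearest point, then
$$\psi_t-|\nabla\psi|H_{F_t}(y)=-\sigma a^sH_{F_t}(y)\le\sigma\kappa .$$
Letting $R\to\infty$, we obtain the speed limit
$$\operatorname{dist}(x,F_{t'})^\sigma\le\operatorname{dist}(x,F_t)^\sigma+\sigma\kappa(t-t')\qquad(t'<t).\tag{4.1}$$

**Proof of Theorem 2.** By scaling, assume $(0,0)\in F$ and $r=1$. Choose $\tau$ with $(1+\sigma\kappa)\tau=4^{-\sigma}$, and fix $x$ with $|x|^\sigma\le\tau/2$. By (4.1), $a(t)<1/4$ on $[-\tau,0]$.

Let $\mathcal M$ be the centred Hardy–Littlewood maximal operator. Let $T_x$ be the set of $t\in[-\tau,0]$ such that
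$$x\in F_t\qquad\text{or}\qquad\mathcal M\chi_{F_t\cap B_1}(x)>\theta_0/|B_2| .$$
For $t\notin T_x$, (H2) applies at the nearest point $y$, because $B_a(y)\subset B_{2a}(x)\subset B_1$. So Lemma 4.1 applies with $g=-1$ off $T_x$ and $g=\sigma\kappa$ on $T_x$. It gives
$$-\tau/2\le a(-\tau)^\sigma-a(0)^\sigma\le-(\tau-|T_x|)+\sigma\kappa|T_x| .$$
Hence $|T_x|\ge c$. Integrating in $x$ and using the weak $(1,1)$ inequality, we get $c\le C\int_{-\tau}^0|F_t\cap B_1|\,dt$. ∎

## 5. Flat weak flows are classical

We use improvement of flatness by compactness, as in [CRS]. To obtain a classical solution we need $\alpha>s$, and in this range the far field is much larger than the flatness. To leading order, however, the far field only translates the interface. We therefore use a notion of flatness that ignores translations, and we linearize in a moving frame.

Fix $c_0\in(0,1)$ with $\sigma\kappa c_0\le8^{-\sigma}$, and put $J=[-c_0,0]$. For a time interval $J'$ define
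$$\omega(R,J')=\min_{|e|=1}\ \sup\{(x-y)\cdot e:\ t\in J',\ x\in F_t\cap B_R,\ y\in G_t\cap B_R\}.$$
Clearly $\omega(R,J')\le2R$.

Directions of flatness are almost unique. Suppose $p\in\Gamma_t$, and that unit vectors $e,e'$ satisfy $(x-y)\cdot e\le\delta R$ and $(x-y)\cdot e'\le\delta R$ for all $x\in F_t\cap B_R(p)$ and $y\in G_t\cap B_R(p)$. Then
$$|e-e'|\le4\delta.\tag{5.1}$$
To see this, pair $p$ with the point $p+\frac R2\frac{e-e'}{|e-e'|}$, which lies in $F_t$ or in $G_t$.

**Proposition 5.1.** There are universal $\rho,\varepsilon_1\in(0,\frac14)$ with the following property. Suppose a weak flow on $I\supset J$ has $(0,0)\in\Gamma$ and, for some $0<\varepsilon\le\varepsilon_1$,
$$\omega(R,J)\le\varepsilon R^{1+\alpha}\qquad\text{for all }R\ge1 .$$
Then $\omega(\rho,\rho^\sigma J)\le\varepsilon\rho^{1+\alpha}$.

*Proof.* Take any sequence of such flows with $\varepsilon\to0$. It suffices to prove the conclusion along a subsequence, with a universal $\rho$.

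**Step 0: the moving frame.** Rotate so that $e_n$ is optimal for $R=1$. By (5.1), optimal directions at dyadic radii satisfy $|e_R-e_n|\le C\varepsilon R^\alpha$. By (4.1) for $F$ and $G$, there is a point $p(t)\in\Gamma_t\cap\overline B_{1/8}$ for each $t\in J$. Define $b(t)$ by
$$|F_t\cap(B'_{1/2}\times(-\tfrac12,\tfrac12))|=(b(t)+\tfrac12)|B'_{1/2}| .$$
Then $b$ is continuous and $|b-p_n|\le\varepsilon$. Pairing points with $p(t)$, we obtain
$$F_t\subset\{x_n-b(t)\le C\varepsilon(1+|x|)^{1+\alpha}\},\qquad G_t\subset\{x_n-b(t)\ge-C\varepsilon(1+|x|)^{1+\alpha}\}.\tag{5.2}$$

Let $Z_S=B'_S\times(-S,S)$, and put
$$T(t)=2\int_{Z_2^c}\big(\chi_{\{y_n<b(t)\}}-\chi_{F_t}\big)K(b(t)e_n-y)\,dy,\qquad a(t)=b(-c_0)-\int_{-c_0}^tT .$$
The function $T$ is continuous and $|T|\le C$.

On the segment $\{x'\}\times[-1,1]$, write the highest point of $F_t$ as $a+\varepsilon u_\varepsilon^+(x',t)$ and the lowest point of $G_t$ as $a+\varepsilon u_\varepsilon^-(x',t)$. Write the length of the part of the segment in $F_t$ as $1+a+\varepsilon m_\varepsilon(x',t)$. Put $\beta_\varepsilon=(b-a)/\varepsilon$; this is the average of $m_\varepsilon$ over $B'_{1/2}$. For $x'$ in a bounded set and $\varepsilon$ small, (5.2) gives
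$$u_\varepsilon^-\le m_\varepsilon\le u_\varepsilon^+,\qquad|u_\varepsilon^\pm-\beta_\varepsilon|\le C(1+|x'|)^{1+\alpha}.\tag{5.3}$$
Since $|\Gamma_t|=0$, the construction is symmetric under exchanging $F$ with $G$ and reflecting $x_n$.

**Step 1: the curvature inequality.** Fix $R\ge1$, $S\ge4R$ and $0<\delta\le1$. Suppose that $|x'|\le R$ and that $u_\varepsilon^+(\cdot,t)-v$ attains its maximum over $B'_\delta(x')$ at $x'$, where $|D^2v|\le\Lambda$. Put $\xi=u_\varepsilon^+(x',t)$ and $x=(x',a+\varepsilon\xi)$. We claim that
$$\begin{aligned}\frac{H_{F_t}(x)-T(t)}{\varepsilon}\ge{}&-C\Lambda\delta^{1-s}+2\int_{B'_S\setminus B'_\delta(x')}(\xi-m_\varepsilon(y',t))K(x'-y')\,dy'\\&+2\int_{B'_S\setminus B'_2}(m_\varepsilon-\beta_\varepsilon)K(y')\,dy'-C_RS^{\alpha-\sigma}-o(1),\end{aligned}\tag{5.4}$$
where $o(1)\to0$ uniformly as $\varepsilon\to0$, for fixed $R,S,\delta$.

Write $H_{F_t}(x)=2\,\mathrm{p.v.}\int(\chi_{\{y_n<x_n\}}-\chi_{F_t})K(x-y)\,dy$, and split the integral into three parts.

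* In $Z_S\cap\{|y'-x'|<\delta\}$, the set $F_t$ lies below a graph through $x$ with Hessian at most $\varepsilon\Lambda$. Its tangent half-space contributes zero, by symmetry. So this part is at least $-C\varepsilon\Lambda\delta^{1-s}$.
* In the rest of $Z_S$, the integrand is supported where $|y_n-x_n|\le C_S\varepsilon$. There $K(x-y)=K(x'-y')+o(1)$. Integrating in $y_n$ gives the first integral in (5.4).
* In $Z_S^c$, replace $x$ by $be_n$. Changing the half-space costs $C_R\varepsilon S^{-\sigma}$. The kernel changes by at most $C_R|y|^{-n-\sigma}$. By (5.2), $F_t\Delta\{y_n<b\}$ has measure at most $C\varepsilon r^{n+\alpha}$ in $B_r$ for $r\ge1$. So changing the kernel costs $C_R\varepsilon S^{\alpha-\sigma}$. What remains is $T(t)$ minus the corresponding integral over $Z_S\setminus Z_2$. Evaluating the latter as in the previous item gives the second integral in (5.4).

This proves the claim.

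We shall use the functions $\psi=(x_n-a(t))/\varepsilon-v(x',t)$. With $W=(1+\varepsilon^2|\nabla v|^2)^{1/2}$, they satisfy
$$\psi_t-|\nabla\psi|H=-v_t-W\,\frac{H-T}{\varepsilon}+O(\varepsilon).\tag{5.5}$$

**Step 2: the frame follows the interface.** Take $v=M|x'|^2$ and $D=\overline{B'_2}\times[-1,1]$ in Lemma 4.1, with $(\lambda,\mu)$ containing the range of $f$. By (5.3), for a large universal $M$ the maximum points have $|x'|<1$, and $|f-\beta_\varepsilon|\le C$.

By (5.5) and (5.4) with $R=\delta=1$ and $S=4$, we may take $g=C$. Since $\beta_\varepsilon(-c_0)=0$, we get $\beta_\varepsilon\le C$ on $J$. By symmetry, $|\beta_\varepsilon|\le C$.

**Step 3: uniform convergence.** This step uses a growth argument in the spirit of [Sil]. Pass to a subsequence along which the hypographs of $u_\varepsilon^+$ and the epigraphs of $u_\varepsilon^-$ converge in the Kuratowski sense. The limits define functions $u^+\ge u^-$, which are upper and lower semicontinuous respectively. We show that they agree for $t>-c_0$.

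Suppose $\gamma=u^+(z,t_0)-u^-(z,t_0)>0$. For $A>0$ to be chosen, put
$$\overline U=u^+(z,t_0)+A/4,\qquad\underline U=u^-(z,t_0)-A/4 .$$
There is $r\in(0,1)$ such that, for small $\varepsilon$, we have $\underline U\le u_\varepsilon^\pm\le\overline U$ whenever $|x'-z|<r$ and $|t-t_0|<r$. For $\delta<r/3$, let $q_\varepsilon(t)\ge0$ be the average of $\overline U-m_\varepsilon(\cdot,t)$ over $B'_{3\delta}(z)\setminus B'_{2\delta}(z)$.

Apply Lemma 4.1 at times near $t_0$, with
$$v=A|x'-z|^2/\delta^2,\qquad D=\overline{B'_{2\delta}}(z)\times[-1,1],\qquad\lambda=\overline U-A,\qquad\mu>\overline U .$$
If $f(t)>\lambda$, a maximum point has $|x'-z|<\delta$ and $\xi>\overline U-A$. Hence $\xi-m_\varepsilon\ge-A+(\overline U-m_\varepsilon)$ on $B'_r(z)$.

Use (5.4) with $R=|z|+1$ and $S=4R$. The Hessian term and the part of the first integral over $B'_r(z)$ add up to at least $\delta^{-\sigma}(cq_\varepsilon-CA)$. Apart from $o(1)$, the other terms are bounded independently of $\delta$. So for $\delta$ small, and then $\varepsilon$ small, we may take
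$$g(t)=\delta^{-\sigma}\big(C_*A-c_*q_\varepsilon(t)\big),$$
with $C_*,c_*>0$ universal.

Choose $\tau=1/(4C_*)$ and $A=c_*\gamma\tau/4$, and put $t_1=t_0-\tau\delta^\sigma$. Note that $(\overline U-m_\varepsilon)+(m_\varepsilon-\underline U)\ge\gamma$. By symmetry, and after passing to a subsequence, we may therefore assume
$$\int_{t_1}^{t_0}q_\varepsilon\ge\gamma\tau\delta^\sigma/2 .$$

By the definition of $u^+$, there are $t_\varepsilon\to t_0$ with $f(t_\varepsilon)\ge\lambda+3A/4-o(1)$. On any subinterval of $[t_1,t_\varepsilon]$, the function $\hat f$ increases by at most $A/4+o(1)$. So $f>\lambda$ throughout $[t_1,t_\varepsilon]$. Lemma 4.1 now gives
$$-A\le f(t_\varepsilon)-f(t_1)\le A/4-c_*\gamma\tau/2+o(1)=-7A/4+o(1),$$
a contradiction.

Thus $u_\varepsilon^\pm$ and $m_\varepsilon$ converge locally uniformly on $\mathbb R^{n-1}\times(-c_0,0]$ to a continuous function $u$ with $|u|\le C(1+|x'|)^{1+\alpha}$. Likewise $\beta_\varepsilon$ converges to a continuous function $\beta$ with $|\beta|\le C$.

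**Step 4: the limit equation.** Suppose $v$ is smooth and $u-v$ has a strict local maximum at $(z,t)\in B'_1\times(-c_0,0)$. Then $u_\varepsilon^+-v$ has local maxima converging to this point. Apply (S2), (5.4) and (5.5) there. Letting $\varepsilon\to0$ and then $S\to\infty$, we get, for small $\delta$,
$$v_t+2\int_{|y-z|>\delta}\Big[(u(z,t)-u(y,t))K(z-y)+\chi_{\{|y|>2\}}(u(y,t)-\beta(t))K(y)\Big]dy\le C\Lambda\delta^{1-s}.$$
The integral is over $\mathbb R^{n-1}$, and it converges because $\alpha<\sigma$. The symmetric inequality holds at minima.

Let $\zeta\in C_c^\infty(B'_3)$ equal $1$ on $B'_2$. Then $\tilde u=\zeta u$ is a bounded continuous viscosity solution of
$$\tilde u_t+c_{n,s}(-\Delta)^{\sigma/2}\tilde u=\tilde g\qquad\text{in }B'_1\times(-c_0,0),$$
where
$$\tilde g(z,t)=2\int_{|y|>2}\big[(1-\zeta(y))u(y,t)K(z-y)-(u(y,t)-\beta(t))K(y)\big]dy .$$
The function $\tilde g$ is continuous. It and each of its $z$-derivatives are universally bounded.

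We use two standard facts about this linear equation with constant coefficients. First, continuous viscosity solutions are distributional solutions, by sup- and inf-convolution. Second, a bounded distributional solution with bounded right-hand side satisfies interior $C^{\sigma'}$ estimates in space for every $\sigma'<\sigma$ [FR, Theorem 1.3].

Since $\sigma>1$, this bounds $\nabla\tilde u$. Cutting off in space changes the right-hand side, in the interior, by a function smooth in $z$. So we can differentiate the equation and iterate, which bounds all spatial derivatives. The equation then bounds $\partial_t\nabla u$. Hence
$$|D^2u|+|\partial_t\nabla u|\le C\qquad\text{on }B'_{1/2}\times(-c_0/2,0).$$

By continuity, $p=\nabla u(0,0)$ exists and $|\nabla u-p|\le C\rho$ on $B'_\rho\times\rho^\sigma J$. For $t\in\rho^\sigma J$, $x\in F_t\cap B_\rho$ and $y\in G_t\cap B_\rho$, we get
$$x_n-y_n\le\varepsilon\big(u_\varepsilon^+(x',t)-u_\varepsilon^-(y',t)\big)\le\varepsilon\big(p\cdot(x'-y')+C\rho^2+o(1)\big).$$
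Take $e$ parallel to $(-\varepsilon p,1)$, and choose $\rho$ with $C\rho^2\le\rho^{1+\alpha}/2$. ∎

**Proof of Theorem 3.** Let $\eta>0$ be small. If $\varepsilon_*$ is small enough, Theorem 2 gives
$$F\cap Q_{9/10}\subset\{x_n\le\eta\},\qquad G\cap Q_{9/10}\subset\{x_n\ge-\eta\}.$$
Centre the definition of $\omega$ at any $(x_0,t_0)\in\Gamma\cap Q_{3/4}$. Put $r_0=1/10$ and $C_4=2r_0^{-\alpha}$. Choose $r_1\le r_0$ with $C_4r_1^\alpha\le\varepsilon_1$. We claim that
$$\omega(r,r^\sigma J)\le C_4r^{1+\alpha}\qquad(0<r\le r_0).$$

For small $\eta$ this holds on $[\rho r_1,r_0]$. Suppose it holds on $[r,r_0]$ for some $r\le r_1$. Then $\omega(R,r^\sigma J)\le C_4R^{1+\alpha}$ for all $R\ge r$, where for $R\ge r_0$ we use the trivial bound $2R$. Proposition 5.1, rescaled with $\varepsilon=C_4r^\alpha$, gives the claim at radius $\rho r$. The claim follows by induction.

By (5.1), the optimal directions converge at rate $r^\alpha$ to a unit vector $\nu=\nu(x_0,t_0)$. Thus
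$$(x-y)\cdot\nu\le Cr^{1+\alpha}\quad\text{for }x\in F_t\cap B_r(x_0),\ y\in G_t\cap B_r(x_0),\ t\in t_0+r^\sigma J.\tag{5.6}$$
Also $|\nu-e_n|\le C(r^\alpha+\eta/r)$ for every $r\le r_0$. So $|\nu-e_n|\le\frac14$ if $\eta$ is small.

Take $t=t_0$ in (5.6), with $x=x_0$ or $y=x_0$. It follows that each segment $\{x'\}\times[-\eta,\eta]$ with $|x'|<2/3$ meets $\Gamma_t$ exactly once. The resulting function $u$ has a closed graph, so it is continuous. It is differentiable in $x'$, with normal $\nu$.

By (4.1), $u$ is $1/\sigma$-Hölder in time. Given two points of $\Gamma$, apply (5.1) and (5.6) at the earlier one, with radius comparable to their parabolic distance. This gives the stated estimate for $\nabla u$.

The contribution of $B_\delta(x)$ to $H_{F_t}(x)$ is uniformly $O(\delta^{\alpha-s})$, and the remaining part is continuous in $(x,t)$. Hence $V=-\sqrt{1+|\nabla u|^2}\,H_{F_t}$ is continuous on the graph. Apply Lemma 4.1 with $\psi=x_n-M|x'-z|^2$, and let $M\to\infty$. This gives
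$$u(z,t_2)-u(z,t_1)\le\int_{t_1}^{t_2}V(z,t)\,dt .$$
The subflow $G$ gives the reverse inequality, so $u_t=V$. ∎

Moving the top of the cylinder slightly forward in time gives the following criterion at interior times.

**(R)** A point $(x,t)\in\Gamma$ is regular if $|(F\Delta(\Pi\times\mathbb R))\cap Q_r(x,t)|<\varepsilon_*r^{n+\sigma}$ for some cylinder $Q_r(x,t)\subset\mathbb R^n\times I$ and some half-space $\Pi$ with $x\in\partial\Pi$.

## 6. Partial regularity

### 6.1. Proof of Theorem 4(a)

We first show that *every point admitting a test function as in (S2) is regular*. Let the point be $(0,0)$, with $\nabla\varphi$ pointing along $e_n$. Near this point, $F\cap\{t\le0\}\subset\{x_n\le C_\varphi(|x|^2+|t|)\}$. Rescale by $(x,t)\mapsto(x/r,t/r^\sigma)$. As $r\to0$, the rescaled flows satisfy $F\cap\{t\le0\}\subset\{x_n\le o(1)\}$ on compact sets.

Fix $A\in(0,\frac12)$. Apply Lemma 4.1 to the rescaled flow, with $\psi=x_n-A|x'|^2$, $D=\overline B_4$, $\lambda=-A$ and $\mu=1$. If $f(t)>-A$ and $r$ is small, a maximum point $x$ has $|x'|^2<2$ and $|x_n|<A$.

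The set $\Omega=\{y_n\le\min(f(t)+A|y'|^2,A)\}$ has $x\in\partial\Omega$ and $H_\Omega(x)\ge-CA$. It contains $\{y_n\le-A\}$. It also contains the part of $F_t$ in a ball whose radius tends to infinity as $r\to0$. Hence, for small $r$,
$$H_{F_t}(x)\ge c\,q(t)-CA,\qquad q(t)=|(B_1\cap\{y_n<0\})\setminus F_t| .$$
So we may take $g=C_*A-c_*q$, with universal $C_*\ge1$ and $c_*>0$.

Put $\tau=1/(2C_*)$. Since $f(0)\ge0$, Lemma 4.1 shows first that $f>-A$ on $[-\tau,0]$, and then that $\int_{-\tau}^0q\le CA$. As $A$ is arbitrary and $\tau$ is universal, (R) applies at radius $\tau^{1/\sigma}$.

Now fix $x\in\mathbb Q^n$. By (4.1), $\operatorname{dist}(x,F_t)^\sigma$ is differentiable at a.e. time at which it is finite. If it is also positive at such a time, every nearest point admits the test function $-|y-x|^\sigma+pt$ with $p$ large, and so is regular. The same holds for $G$.

Since $\Gamma_t$ is closed and null, these nearest points are dense in $\Gamma_t$ for a.e. $t$. Density in $\Gamma$ follows from (4.1), and openness holds by definition. ∎

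### 6.2. Proof of Theorem 4(b)

Let $\mu_t^h=h^{-1}\chi_{E_k\Delta E_{k-1}}dx$, where $k=\lfloor t/h\rfloor\ge1$. Along a subsequence, $\mu_t^h\,dt$ converges to a measure $\mu$ that is finite on bounded time intervals. By Fatou's lemma and differentiation of measures, a.e. $t>0$ satisfies
$$\liminf_h\mu_t^h(\mathbb R^n)<\infty,\qquad\mu(\mathbb R^n\times[t-\tau,t])\le C_t\tau\quad(0<\tau<t).$$
Fix such a $t$ with $\Gamma_t\ne\emptyset$. Take a further subsequence along which $\mu_t^h$ has bounded mass and converges to a measure $\mu_*$. We remove three sets of dimension at most $n-\sigma=n-1-s$.

**Step 1: blow-ups are static.** For $t'\in[t-r^\sigma,t]$,
$$|(E(t)\Delta E(t'))\cap B_r(x)|\le\mu\big(\overline B_r(x)\times[t-r^\sigma,t]\big).$$
The set of $x$ for which the right side exceeds $r^n/|\log r|$ can be covered by $C_tr^{\sigma-n}|\log r|$ balls of radius $3r$. The points lying in infinitely many of these sets, for $r=2^{-j}$, form a set of dimension at most $n-\sigma$. At every other point,
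$$\sup_{t'\in[t-r^\sigma,t]}|(E(t)\Delta E(t'))\cap B_r(x)|=o(r^n).\tag{6.1}$$

**Step 2: blow-ups are cones.** We use the Caffarelli–Silvestre extension $U$ of $\chi_E$ to $\mathbb R^n\times\{y>0\}$; see [CRS, Section 7]. It minimizes $\int y^{1-s}|\nabla U|^2$ among functions with trace $\chi_E$, and the minimum is a constant multiple of $P(E)$. Its energy in a half-ball of radius $2r$ controls $L(E\cap B_r,B_r\setminus E)$.

Fix $x$ and take it as the origin. Let $Z$ be the position vector in $\mathbb R^{n+1}_+$. Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define
$$\mathcal E(r)=\int y^{1-s}|\nabla U|^2\zeta(|Z|/r),\qquad\mathcal N(r)=\int y^{1-s}\Big(\nabla U\cdot\frac Z{|Z|}\Big)^2\,|\zeta'(|Z|/r)|\,\frac{|Z|}r .$$

First take $E=E_k$, and deform $U$ by the flow of $X=\zeta(|Z|/r)Z$. The derivative of the energy is
$$\int|\nabla U|^2\operatorname{div}(y^{1-s}X)-2y^{1-s}\nabla U\cdot DX\,\nabla U=(n-s)\mathcal E-r\mathcal E'+2\mathcal N .$$
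By the minimality of $U$ and of $E_k$, this equals a constant multiple of
$$\frac1h\int_{E_k}\operatorname{div}(d_{k-1}X)=\frac1h\int(\chi_{E_k}-\chi_{E_{k-1}})\operatorname{div}(d_{k-1}X),$$
where $X$ is restricted to $\mathbb R^n$. Here we used that $\min(d_{k-1},0)X$ is Lipschitz with compact support, so its divergence has integral zero.

By Lemma 3.1(a), the last expression has absolute value at most $Cr\mu_t^h(B_r)$ for $r\ge\ell$. Therefore
$$(r^{s-n}\mathcal E)'\ge2r^{s-n-1}\mathcal N-Cr^{s-n}\mu_t^h(B_r).$$
Integrate over $[\rho,1]$ and let $h\to0$. By lower semicontinuity, the extension of $\chi_{E(t)}$ satisfies
$$\rho^{s-n}\mathcal E(\rho)+2\int_\rho^1r^{s-n-1}\mathcal N\,dr\le CP(E_0)+C\int_0^1r^{s-n}\mu_*(\overline B_r(x))\,dr.\tag{6.2}$$

For each $\beta>n-\sigma$ we have $\mu_*(B_r(x))=O(r^\beta)$ at $\mathcal H^\beta$-a.e. $x$. So the right side of (6.2) is finite outside a set of dimension at most $n-\sigma$.

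Where it is finite, the first term in (6.2) shows that the sets $(E(t)-x)/r$ are precompact in $L^1_{\rm loc}$ as $r\to0$. The second term shows that the extension of every limit has zero radial derivative. Hence every limit $Y$ is a cone, and $L(Y\cap B_1,B_1\setminus Y)$ is bounded by a constant depending on $x$.

**Step 3: cone splitting.** This is the classical argument; compare [Sim, Chapter 3]. Call a cone *elementary* if it is $\emptyset$, $\mathbb R^n$ or a half-space. Let $\Sigma$ be the set of points retained in Step 2 at which no limit cone is elementary. We show that $\dim_{\mathcal H}\Sigma\le n-2$.

Metrize $L^1_{\rm loc}$ convergence of sets. Let $\mathcal K_j$ be the compact family of cones with $L(Y\cap B_1,B_1\setminus Y)\le j$ and distance at least $1/j$ from the elementary cones. Then $\Sigma=\bigcup_j\Sigma_j$, where $\Sigma_j$ consists of the points whose limit cones all lie in $\mathcal K_j$. For every $\delta>0$, $\Sigma_j$ is the union over $i$ of the sets
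$$A_i=\{x\in\Sigma_j:\ \operatorname{dist}((E(t)-x)/r,\mathcal K_j)\le\delta\text{ for all }r\le1/i\}.$$

Given $\eta>0$, we can choose $\delta$ so that, for all $i$, $x\in A_i$ and $r\le1/i$, the set $A_i\cap B_r(x)$ lies within $\eta r$ of an affine $(n-2)$-plane. Otherwise compactness gives a cone $Y\in\mathcal K_j$ that is also a cone about $n-1$ linearly independent points. Then $Y$ is invariant under translations in those directions, so it is elementary, a contradiction.

Thus $A_i\cap B_r(x)$ is covered by $C\eta^{2-n}$ balls of radius $\eta r$ centred on $A_i$. Iterating gives $\dim_{\mathcal H}\Sigma_j\le n-2+C/|\log\eta|$. Now let $\eta\to0$.

**Conclusion.** Let $x\in\Gamma_t$ lie outside the three exceptional sets. By (6.1), some sequence of parabolic rescalings of $F$ at $(x,t)$ converges in $L^1(Q_1)$ to a static elementary cone. Theorem 2, applied to $F$ and $G$, excludes $\emptyset$ and $\mathbb R^n$. So the cone is a half-space, and $(x,t)$ is regular by (R). ∎

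### 6.3. Proof of Theorem 4(c)

Here constants may depend on the initial data. Bounded sets remain bounded under the scheme, by Lemma 3.1(a).

For bounded sets, write $E\Subset\tilde E$ if $\operatorname{dist}(\operatorname{spt}E,\operatorname{spt}\tilde E^c)>0$. This relation passes to any minimizers $E',\tilde E'$ of the next step. Indeed, $d_{E+z}>d_{\tilde E}$ for all small $z$. Comparing with the intersection and the union, and using the submodularity of $P$, gives
$$\int_{(E'+z)\setminus\tilde E'}(d_{E+z}-d_{\tilde E})\le0 .$$
Hence $E'+z\subset\tilde E'$ for all small $z$.

**Positive curvature.** Let $y$ maximize $d_0$ on $\operatorname{spt}E_1$, and put $\delta=d_0(y)\le C_1\ell$. Suppose $\delta\ge0$. For small $h$, the $C^2$ set $\{d_0\le\delta\}$ has positive curvature. It contains $E_1$ and touches it at $y$. So $H_{E_1}(y)>0$, contradicting Lemma 3.1(b).

Thus $E_1\Subset E_0$, and by comparison $E_{k+1}\subset E_k$ for all $k$. The variation is at most $|E_0|$.

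**Almost every level.** We average over levels, as in [ES]. By Sard's theorem, it suffices to consider a compact interval $[\lambda_1,\lambda_2]$ of positive regular values of $u_0$. For each $h=1/j$ and each $\lambda$, choose a discrete flow $E_k^\lambda$ from $E_0^\lambda=\{u_0>\lambda\}$.

The initial sets have interior and exterior tangent balls of a uniform radius. Lemma 3.1(a), together with Lemma 3.2(a) at the centres of these balls, shows that the first step moves the boundary by at most $Ch$. So for some $M$ and all small $h$,
$$E_0^{\lambda+Mh}\Subset E_1^\lambda\Subset E_0^{\lambda-Mh}.$$
By comparison, both $E_k^\lambda$ and $E_{k+1}^\lambda$ lie between $E_k^{\lambda+Mh}$ and $E_k^{\lambda-Mh}$. Hence
$$|E_{k+1}^\lambda\Delta E_k^\lambda|\le D_k(\lambda):=|E_k^{\lambda-Mh}|-|E_k^{\lambda+Mh}| .$$

The volumes are uniformly bounded, by the isoperimetric inequality. So $\int_{\lambda_1}^{\lambda_2}D_k\,d\lambda\le Ch$. By Fatou's lemma,
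$$\liminf_h\sum_ke^{-kh}D_k(\lambda)<\infty\qquad\text{for a.e. }\lambda .$$
For such $\lambda$, Theorem 1 gives a flat flow of finite variation.

Finally, by [CMP], the level set version of the scheme converges to the unique viscosity solution $u$ with initial datum $u_0$. By the comparison above, every flat flow from $\{u_0>\lambda\}$ satisfies, up to null sets,
$$\{u(\cdot,t)>\lambda\}\subset E(t)\subset\{u(\cdot,t)\ge\lambda\}.$$
For all but countably many $\lambda$, the set $\{u=\lambda\}$ is null in space-time. This determines $E(t)$ for a.e. $t$, and then for every $t$ by (1.1). ∎
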